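\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[A reverse Miyaoka inequality]{On positivity of cotangent bundles and a reverse Miyaoka inequality for Calabi--Yau manifolds}
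\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the cotangent bundle of a polarized Calabi--Yau manifold becomes nef on a general surface after a twist which depends only on the dimension, on the Seshadri constant at a very general point, and on the degrees of the rational curves which cover divisors. We deduce that $c_2(X)\cdot L^{n-2}\le C_n(L^n)^{1-2/n}$ for every ample divisor $L$ on a simply connected Calabi--Yau $n$-fold all of whose non-trivial pseudo-effective line bundles are big. In particular, Ricci-flat metrics of volume one on strict Calabi--Yau $n$-folds of Picard number one have uniformly bounded $L^2$ curvature.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\C$. A \emph{Calabi--Yau manifold} is a smooth projective variety $X$ of dimension $n\ge2$ with $K_X\equiv0$.

The finiteness of {\bf B}-representations reduces semi-log canonical abundance to the log canonical case (cf. \cite{HX16,FG14}), and a proof of the latter has been announced in \cite{OpenAI26}. Abundance leaves the fibers of the Iitaka fibration as building blocks, and the basic open question about them is whether they are bounded. Simply connected Calabi--Yau threefolds with a fibration are bounded by \cite{EFGMS25}. Without a fibration much less is known, even when the Picard number is one.

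If simply connected Calabi--Yau $n$-folds are bounded up to deformation, then the scale invariant Chern numbers of those of Picard number one must be bounded. The first of these numbers is
$$c_2(X)\cdot L^{n-2}\,/\,(L^n)^{1-2/n},$$
where $L$ is ample. It is non-negative (cf. \cite{Yau78,Miyaoka87}), and up to a constant it is the square of the $L^2$ norm of the curvature of the Ricci-flat metric of volume one. Our first aim is to bound it from above.

\begin{theorem}\label{t-main}
For each $n\ge 2$ there is a constant $C_n$ with the following property. Let $X$ be a simply connected Calabi--Yau $n$-fold on which every pseudo-effective line bundle is either numerically trivial or big. Then
$$c_2(X)\cdot L^{n-2}\le C_n\,(L^n)^{1-2/n}$$
for every ample $\Q$-divisor $L$. If $X$ has Picard number one, then one may take $C_n=10^8(n+1)^{18}$.
\end{theorem}

The hypothesis holds whenever the Picard number is one. It also holds for some manifolds with an infinite group of birational automorphisms (cf. \cite{Oguiso14}).

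The second theme of the paper, from which \eqref{t-main} is derived, is the positivity of the cotangent bundle of an arbitrary Calabi--Yau manifold. We need the following notation.

\begin{definition}\label{d-main}
Let $X$ be a Calabi--Yau $n$-fold and $L$ an ample $\Q$-divisor. Put $A=5000n^3$.
\begin{enumerate}
\item $\eps(L,x)=\inf_{B\ni x}(L\cdot B)/\mult_xB$ is the Seshadri constant at $x$, where $B$ runs over the irreducible curves through $x$. We write $\eps(L)$ for its value at a very general point.
\item For a prime divisor $D$, let $\eta(L,D)$ be the infimum of the numbers $b$ such that a very general point of $D$ lies on a rational curve $\ell\subset D$ with $L\cdot\ell\le b$. Let $\eta(L)$ be the infimum of $\eta(L,D)$ over all $D$ such that $(A/\eps(L))L-D$ is pseudo-effective. The infimum of the empty set is $+\infty$.
\end{enumerate}
For a vector bundle $E$ and a real number $\lambda$, we say that $E\langle\lambda L\rangle$ is \emph{nef} if $c_1(\cO_{\P(E)}(1))+\lambda L$ is nef on the bundle $\P(E)$ of rank one quotients.
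\end{definition}

\begin{theorem}\label{t-nef}
Let $X$ be a Calabi--Yau $n$-fold and $L$ an ample $\Q$-divisor. Put
$$\lambda_0=\frac{132n^2}{\eps(L)}\qquad\mbox{and}\qquad\lambda=\frac{A}{\eps(L)}+\frac{2n^2}{\eta(L)}.$$
\begin{enumerate}
\item There is a dense open subset $X^0\subset X$ such that $\Omega_X\langle\lambda_0L\rangle$ is nef on every irreducible curve which meets $X^0$.
\item $\Omega_X\langle\lambda L\rangle$ is nef on a general complete intersection surface cut out by suitable multiples of $L$.
\item $c_2(X)\cdot L^{n-2}\le\binom{n+1}{2}\lambda^2L^n$.
\end{enumerate}
\end{theorem}

Note that the class $\lambda L$ does not change when $L$ is rescaled. It may be a very small fraction of any ample line bundle on $X$. Since $\eps(L)$ and $\eta(L)$ are both at least $\inf_x\eps(L,x)$, part (3) bounds $c_2(X)\cdot L^{n-2}$ in terms of $n$, $L^n$ and the global Seshadri constant, with no hypothesis on $X$.

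One consequence is a numerical criterion for the existence of uniruled divisors.

\begin{corollary}\label{c-uniruled}
Let $X$ be a Calabi--Yau $n$-fold and $L$ an ample $\Q$-divisor such that
$$c_2(X)\cdot L^{n-2}>\binom{n+1}{2}\frac{A^2L^n}{\eps(L)^2}.$$
Then $X$ contains a uniruled prime divisor $D$ with $D\cdot L^{n-1}\le AL^n/\eps(L)$.
\end{corollary}

Another consequence is the following uniform estimate.

\begin{corollary}\label{c-curv}
There are constants $C_n'$ such that, for $X$ as in \eqref{t-main}, the following hold.
\begin{enumerate}
\item If $h^{2,0}(X)=0$, then every Ricci-flat K\"ahler metric on $X$ satisfies
$$\int_X|{\rm Rm}|^2\,d{\rm vol}\le C_n'\,{\rm Vol}(X)^{1-2/n}.$$
\item If $n=3$, then $0\le h^0(X,L)-L^3/6\le C_3'(L^3)^{1/3}$ for every ample line bundle $L$.
\end{enumerate}
\end{corollary}

\begin{rmk}
The closest earlier work is that of K. Xu \cite{Xu26}, who bounds Picard numbers of Calabi--Yau varieties, and all their Betti numbers in dimension at most four. His arguments involve the diagonal of $X\times X$, as do the bundles of principal parts used here. For threefolds, upper bounds for $c_2(X)\cdot L$ which are linear in $L^3$ are well known (cf. \cite{KW14}). Positivity thresholds for twisted cotangent bundles of K3 surfaces and hyperk\"ahler manifolds were studied in \cite{GO20,AH21}.

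Our estimate of Seshadri constants rests on the differentiation technique of Ein--K\"uchle--Lazarsfeld \cite{EKL95}. The principle that a small Seshadri constant produces a foliation is due to Nakamaye and Hwang--Keum (cf. \cite{Nakamaye03,HK03}). The principle that negativity along a curve forces multiplicity of the base locus goes back to Demailly (cf. \cite{Demailly92}). The results of \cite{OpenAI26,Xu26,EFGMS25} are not used in the proofs.
\end{rmk}

\begin{rmk}
These results fall short of the boundedness of Calabi--Yau manifolds: we do not bound the degree of a polarization. We also do not know whether the term involving $\eta(L)$ can be dropped from \eqref{t-nef}(3). It is needed in \eqref{t-nef}(2), as one sees from a K3 surface with a $(-2)$-curve of small degree. No attempt has been made to optimize the constants.
\end{rmk}

\section{Construction of twisted symmetric differentials}

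In this section and the next, $X$ is a Calabi--Yau $n$-fold, $\Omega=\Omega_X$, $L$ is an ample $\Q$-divisor and $\eps=\eps(L)$. We put $s_j=\rk S^j\Omega=\binom{j+n-1}{n-1}$.

We will use the following theorem of Campana--Peternell and Campana--P\u{a}un, which extends Miyaoka's generic semi-positivity.

\begin{theorem}[\cite{CP11,CP19}]\label{t-cp}
Let $Y$ be a smooth projective variety with $K_Y$ pseudo-effective. Then every torsion free quotient of a tensor power of $\Omega_Y$ has pseudo-effective determinant.
\end{theorem}

As $K_X\equiv0$, it follows that $-c_1(Q)$ is pseudo-effective for every subsheaf $Q\subset S^j\Omega$. In particular $\Omega$ is slope semistable with respect to $L$.

The statement of \eqref{t-nef} is invariant under rescaling $L$. By the theorem of Mehta--Ramanathan \cite{MR82}, we may therefore assume that $L$ is very ample and that $\Omega$ is semistable on a general complete intersection curve of members of $|L|$. Since we are in characteristic zero, all $S^j\Omega$ are then semistable on this curve.

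The next lemma is a simple case of the Le Potier--Simpson estimate. What matters for us is that its leading coefficient is sharp and that it does not depend on $j$.

\begin{lemma}\label{l-h0}
Let $j,l\ge0$ and let $Q\subset S^j\Omega\otimes\cO_X(lL)$ be a subsheaf of rank $r$. Then $h^0(X,Q)\le r\,p(l)$, where
$$p(l)=\binom{l+n-1}{n}L^n+\binom{l+n-1}{n-1}=\frac{L^n}{n!}\,l^n+O(l^{n-1}).$$
\end{lemma}
\begin{proof}
Choose a flag $X=X_n\supset\dots\supset X_1$ cut out by general members of $|L|$. Then $Q|_{X_i}$ is a subsheaf of $(S^j\Omega\otimes\cO_X(lL))|_{X_i}$ for each $i$. The restriction sequences give
$$h^0(X,Q)\le\sum_{a\in\N^{n-1}}h^0\big(X_1,Q(-|a|L)|_{X_1}\big).$$
The bundle $Q(-|a|L)|_{X_1}$ has rank $r$ and maximal slope at most $(l-|a|)L^n$. So it has no sections if $|a|>l$. Otherwise it has no sections after subtracting $(l-|a|)L^n+1$ points, and each point lowers $h^0$ by at most $r$. Summing over $a$ proves the lemma.
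\end{proof}

\begin{prop}\label{p-gen}
There are pairs of positive integers $(j,l)$, with $j$ arbitrarily large and $l/j\le66n/\eps$, such that the global sections of $S^j\Omega\otimes\cO_X(lL)$ generate a subsheaf of rank at least $\frac{15}{16}s_j$.
\end{prop}
\begin{proof}
Fix $\eps'$ with $\frac{65}{66}\eps<\eps'<\eps$. For a large integer $k$ put
$$m=\lfloor\eps'k\rfloor,\qquad N=32n,\qquad l=(N+1)k,\qquad s=\sum_{j=0}^ms_j.$$
The system $|kL|$ separates $m$-jets at a very general point (cf. \cite[5.1.17]{Lazarsfeld04}). Hence the bundle of principal parts $P^m(kL)$, which has rank $s$, contains a subsheaf isomorphic to $\cO_X^{\oplus s}$. This bundle has a filtration with quotients $S^j\Omega\otimes\cO_X(kL)$ for $0\le j\le m$.

Let $r_j$ be the rank of the subsheaf of $S^j\Omega\otimes\cO_X(lL)$ generated by global sections. Twisting by $NkL$ and applying \eqref{l-h0} to these subsheaves, we obtain
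$$s\cdot h^0(X,NkL)\le\sum_{j=0}^mh^0\big(X,S^j\Omega\otimes\cO_X(lL)\big)\le p(l)\sum_{j=0}^mr_j.$$
As $k\to\infty$, the ratio $h^0(X,NkL)/p(l)$ tends to
$$\Big(\frac{N}{N+1}\Big)^n\ge1-\frac{n}{N+1}>\frac{31}{32}.$$
So for large $k$ we have $\sum_{j\le m}(s_j-r_j)<s/32$. For large $k$ we also have $\sum_{m/2\le j\le m}s_j>s/2$. Therefore $s_j-r_j\le s_j/16$ for some $j$ with $m/2\le j\le m$. For this $j$ and large $k$,
$$\frac lj\le\frac{(64n+2)k}{m}\le\frac{65nk}{m}\le\frac{66n}{\eps}.\qedhere$$
\end{proof}

We also need an elementary count of monomials.

\begin{lemma}\label{l-count}
There is an integer $j_0=j_0(n)$ with the following property. Let $\mu_1\ge\dots\ge\mu_n$ be real numbers with sum zero and with $\iota:=-\mu_n>0$. If $j\ge j_0$, then at least $s_j/8$ of the vectors $\alpha\in\N^n$ with $|\alpha|=j$ satisfy $\langle\alpha,\mu\rangle\le-j\iota/n$.
\end{lemma}
\begin{proof}
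On the standard simplex of dimension $n-1$, the linear function $\langle\cdot,\mu\rangle$ vanishes at the centroid. By Gr\"unbaum's inequality \cite{Grunbaum60}, it is non-positive on a fraction at least $(1-\frac1n)^{n-1}>e^{-1}$ of the volume. Apply to this subset the homothety of ratio $1-\frac1n$ centered at the last vertex, where the function equals $-\iota$. We see that $\langle\cdot,\mu\rangle\le-\iota/n$ on a fraction greater than $e^{-2}>\frac18$ of the volume.

For a convex subset of the $j$-th dilate of the simplex, the number of lattice points differs from the volume by $O(j^{n-2})$, with a constant depending only on $n$. The lemma follows.
\end{proof}

\begin{construction}\label{con}
Fix $(j,l)$ as in \eqref{p-gen} with $j\ge j_0$, and put $\cE=S^j\Omega\otimes\cO_X(lL)$. Choose sections $\sigma_1,\dots,\sigma_r$ of $\cE$, with $r\ge\frac{15}{16}s_j$, which are linearly independent at the generic point. Let $\mathfrak b\subset\cO_X$ be the ideal of the zero scheme of $\sigma_1\wedge\dots\wedge\sigma_r$, and let $W$ be the divisorial part of this scheme.

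The saturation of the subsheaf generated by the $\sigma_i$ has first Chern class $W$. By \eqref{t-cp} the divisor $rlL-W$ is pseudo-effective, and hence so is $s_jlL-W$.
\end{construction}

\section{Positivity of the cotangent bundle}

This section contains the proof of \eqref{t-nef}. For a non-constant morphism $f:C\to X$ from a smooth projective curve, we put
$$\iota(f)=-\frac{\mu_{\min}(f^*\Omega)}{\deg f^*L}=\frac{\mu_{\max}(f^*T_X)}{\deg f^*L}\ge0.$$
This number is unchanged by finite covers of $C$, and $f^*\Omega\langle tL\rangle$ is nef if and only if $t\ge\iota(f)$ (cf. \cite[6.4]{Lazarsfeld04}).

\begin{prop}\label{p-mult}
If $\iota(f)\ge\lambda_0$, then $\mult_x\mathfrak b\ge js_j/(64n^2)$ for every $x\in f(C)$.
\end{prop}
\begin{proof}
Put $E=f^*\Omega$ and $\iota=\iota(f)$. In this proof all slopes are divided by $\deg f^*L$. Let $\mu_1\ge\dots\ge\mu_n=-\iota$ be the Harder--Narasimhan slopes of $E$, repeated according to rank. Their sum is zero, so
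$$\mu_1\le(n-1)\iota\qquad\mbox{and}\qquad\mu_1-\mu_n\le n\iota.$$
Since $\lambda_0\ge2nl/j$, we also have $l\le j\iota/(2n)$.

Let $\Gamma\subset C\times X$ be the graph of $f$ and $q:C\times X\to X$ the projection. The curve $\Gamma$ is smooth and its conormal bundle is $E$. Call a local frame $e_1,\dots,e_n$ of $q^*\Omega$ \emph{adapted} if, for each $t$, the restrictions $e_i|_\Gamma$ with $\mu_i\ge t$ span the step of the Harder--Narasimhan filtration of $E$ with slopes $\ge t$. Using an adapted frame and a local generator of $q^*\cO_X(lL)$, write a local section of $q^*\cE$ as $\sum_{|\alpha|=j}g_\alpha e^\alpha$. We define its weight to be
$$w=\min_\alpha\big(2n\iota\cdot\ord_\Gamma g_\alpha+\langle\alpha,\mu\rangle\big).$$

Any other adapted frame has the form $e_i'=\sum_hu_{ih}e_h$, where $u_{ih}$ vanishes on $\Gamma$ if $\mu_h<\mu_i$. As $2n\iota>\mu_1-\mu_n$, every term $u_{ih}e_h$ with $\mu_h\ne\mu_i$ has weight strictly greater than $\mu_i$. It follows that $w$ does not depend on the choices, and that it defines a filtration of $q^*\cE$ along $\Gamma$. The graded piece of weight $w$ is the vector bundle
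$$\bigoplus_{2n\iota a+b=w}S^aE\otimes{\rm gr}_b(S^jE)\otimes f^*\cO_X(lL)$$
on $C$. Here $a\in\N$, and ${\rm gr}_b(S^jE)$ is the sum of the summands of slope $b$ in the $j$-th symmetric power of the graded bundle of $E$. It is semistable. So the summand indexed by $(a,b)$ has maximal slope $a\mu_1+b+l$.

Let $\sigma$ be a non-zero global section of $\cE$. The initial term of $q^*\sigma$ is a non-zero global section of the graded piece of weight $w(q^*\sigma)$. Hence $a\mu_1+b+l\ge0$ for one of its summands, and so
$$w(q^*\sigma)=2n\iota a+b\ge a\mu_1+b\ge-l.$$
Thus, if $\langle\alpha,\mu\rangle\le-j\iota/n$, then the coefficient $g_\alpha$ of $q^*\sigma$ satisfies
$$\ord_\Gamma g_\alpha\ge\frac{j\iota/n-l}{2n\iota}\ge\frac{j}{4n^2}.$$

Now let $x=f(c)$ and restrict an adapted frame to $\{c\}\times X$. We obtain a frame of $\cE$ near $x$. By \eqref{l-count}, at least $s_j/8$ rows of the $s_j\times r$ matrix of $\sigma_1,\dots,\sigma_r$ in this frame vanish at $x$ to order at least $j/(4n^2)$. Every $r\times r$ minor involves at least $r-\frac78s_j\ge\frac1{16}s_j$ of these rows. These minors generate $\mathfrak b$.
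\end{proof}

It remains to study the curves cut out on the components of $W$ of large multiplicity. For this we need the foliated bend and break theorem.

\begin{theorem}[\cite{Miyaoka87b,BM16}]\label{t-bm}
Let $Y$ be a smooth projective variety, $M$ a nef divisor and $\cF\subset T_Y$ a foliation. Let $C\subset Y$ be a curve along which $\cF$ is regular and ample. Then through a general point of $C$ there is a rational curve $\ell$ with
$$M\cdot\ell\le2\dim Y\cdot\frac{M\cdot C}{\deg\cF|_C}.$$
\end{theorem}

By a \emph{general surface} we mean the intersection $S$ of general members of $|a_1L|,\dots,|a_{n-2}L|$, where $0\ll a_1\ll\dots\ll a_{n-2}$. If $n=2$, then $S=X$.

\begin{lemma}\label{l-div}
Let $D\subset X$ be a prime divisor and $S$ a general surface. Let $f:C\to X$ be the normalization of the irreducible curve $D\cap S$. Then
$$\iota(f)\le\frac{D\cdot L^{n-1}}{L^n}+\frac{2n^2}{\eta(L,D)}.$$
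\end{lemma}
\begin{proof}
Let $\nu:D^\nu\to X$ be the normalization of $D$, and let $Y\to D^\nu$ be a resolution which is an isomorphism over the smooth locus. By Bertini's theorem, $C$ is the preimage of $S$ in $D^\nu$ and lies in the smooth locus. So we may also regard $C$ as a curve on $Y$. Put
$$\mu=\max\Big\{0,\frac{\mu_{\max}(T_Y|_C)}{L\cdot C}\Big\}\qquad\mbox{and}\qquad d=\frac{D\cdot C}{L\cdot C}=\frac{D^2\cdot L^{n-2}}{D\cdot L^{n-1}}.$$
By the Hodge index theorem, $d\le D\cdot L^{n-1}/L^n$.

We claim that $\mu\le2(n-1)/\eta(L,D)$. We may assume that $\mu>0$. Consider the Harder--Narasimhan filtration of $T_Y$ with respect to the nef and big divisor $L|_Y$. It restricts to that of $T_Y|_C$, by the restriction theorem \cite[5.2]{Langer04} applied successively to its stable factors. Its first step $\cF$ is therefore semistable of positive slope on $C$. By comparing slopes, the map $\wedge^2\cF\to T_Y/\cF$ induced by the Lie bracket is zero. So $\cF$ is a foliation which is regular and ample along $C$, and $\deg\cF|_C\ge\mu\,L\cdot C$. As the curves $C$ cover a dense open subset of $D$, the claim follows from \eqref{t-bm}.

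Let $R$ be the divisorial part of the zero scheme of $\wedge^{n-1}d\nu$ on $D^\nu$. Let $B$ be the conductor divisor, so that $K_{D^\nu}+B\equiv\nu^*D$. We claim that $R\le B$. Let $P\subset D^\nu$ be a prime divisor, lying over a codimension one point $p$ of $D$. If $D$ is regular at $p$, then $\mult_PR=0$. Otherwise the conductor ideal is contained in the maximal ideal $\mathfrak m_p$, and so $\mult_PB\ge b:=\ord_P\mathfrak m_p$. Choose $g\in\mathfrak m_p$ with $\ord_Pg=b$, and choose $x_1,\dots,x_{n-2}\in\cO_{D,p}$ whose residues form a transcendence basis of the residue field. Then $dx_1\wedge\dots\wedge dx_{n-2}\wedge dg$ vanishes along $P$ to order exactly $b-1$. Hence $\mult_PR\le b-1$, which proves the claim. It follows that
$$R\cdot C\le D\cdot C+\deg T_Y|_C\le\big(d+(n-1)\mu\big)\,L\cdot C.$$

Let $T'$ be the saturation of $T_Y|_C$ in $f^*T_X$. The quotient $T'/(T_Y|_C)$ has length $R\cdot C$, and so
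$$\mu_{\max}(T')\le\mu\,L\cdot C+R\cdot C\le(d+n\mu)\,L\cdot C.$$
The differential of a local equation of $D$ embeds the line bundle $f^*T_X/T'$ in $f^*\cO_X(D)$, so its degree is at most $d\,L\cdot C$. We conclude that $\iota(f)\le d+n\mu$, and the lemma follows from the bounds for $d$ and $\mu$.
\end{proof}

\begin{proof}[Proof of \eqref{t-nef}]
(1) By \eqref{p-mult}, we may take $X^0$ to be the complement of the zero set of $\mathfrak b$.

(2) Let $S$ be a general surface. We may assume that \eqref{l-div} holds for each of the finitely many components $D$ of $W$. We may also assume that the curves $D\cap S$ are the only curves of $S$ on which $\mathfrak b$ vanishes, and that $\mathfrak b$ has multiplicity $\mult_DW$ at a general point of $D\cap S$.

It suffices to show that $\iota(f)\le\lambda$ whenever $f$ is the normalization of an irreducible curve of $S$. As $\lambda_0\le\lambda$, we may assume that $\iota(f)\ge\lambda_0$. By \eqref{p-mult}, the curve is $D\cap S$ for a prime divisor $D$ with $\mult_DW\ge js_j/(64n^2)$. By \eqref{con}, the divisor $64n^2(l/j)L-D$ is pseudo-effective. Since
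$$64n^2\,\frac lj\le\frac{4224n^3}{\eps}\le\frac A\eps,$$
so is $(A/\eps)L-D$. Therefore $D\cdot L^{n-1}\le AL^n/\eps$ and $\eta(L,D)\ge\eta(L)$. Now \eqref{l-div} gives $\iota(f)\le\lambda$.

(3) The twisted bundle $E=\Omega|_S\langle\lambda L\rangle$ is nef by (2). So the top self-intersection number of its tautological class, which equals $c_1(E)^2-c_2(E)$, is non-negative. We have $c_1(E)\equiv n\lambda L|_S$ and $c_2(E)=c_2(X)\cdot S+\binom n2\lambda^2L^2\cdot S$. Hence
$$c_2(X)\cdot S\le\Big(n^2-\binom n2\Big)\lambda^2L^2\cdot S=\binom{n+1}2\lambda^2L^2\cdot S.$$
As the class of $S$ is a positive multiple of $L^{n-2}$, this proves (3).
\end{proof}

\section{The reverse Miyaoka inequality}

To deduce \eqref{t-main} from \eqref{t-nef}, we must bound $\eta(L)$ and $\eps(L)$ from below. Until the end of the proof of \eqref{t-main}, $X$ satisfies the hypotheses of that theorem.

\begin{lemma}\label{l-eta}
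$\eta(L)\ge\eps(L)/A$ for every ample $\Q$-divisor $L$.
\end{lemma}
\begin{proof}
A component of the negative part of a divisorial Zariski decomposition is never big (cf. \cite[III.1]{Nakayama04}), whereas every prime divisor on $X$ is big. So the pseudo-effective cone of $X$ is the closed movable cone. In particular, the stable base locus of every big $\Q$-divisor has codimension at least two.

Let $D$ be a prime divisor and $\ell$ an irreducible curve through a very general point of $D$. By the above, every pseudo-effective class is non-negative on $\ell$. Hence every big class is positive on $\ell$, and so $D\cdot\ell\ge1$. If $(A/\eps(L))L-D$ is pseudo-effective, then $(A/\eps(L))L\cdot\ell\ge D\cdot\ell\ge1$.
\end{proof}

The manifold $X$ is not a product, since the pull-back of an ample divisor from a factor would be neither big nor numerically trivial. By the decomposition theorem its holonomy group is ${\rm SU}(n)$ or ${\rm Sp}(n/2)$ (cf. \cite{Beauville83}), and so $\Omega$ is slope stable. Together with \eqref{t-cp} and the hypothesis on $X$, this shows that
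\begin{equation}\label{e-big}
-c_1(E)\mbox{ is big for every subsheaf }E\subset\Omega\mbox{ with }0<\rk E<n.\tag{$*$}
\end{equation}

\begin{lemma}\label{l-beta}
There is a number $\beta>0$, depending only on $n$, such that $M\cdot B\ge\beta\mult_xB$ for every big line bundle $M$ and every irreducible curve $B$ through a very general point $x\in X$. If $X$ has Picard number one, then we may take $\beta=1/n$.
\end{lemma}
\begin{proof}
By Birkar's theorem \cite[Corollary 1.4]{Birkar23}, there is an integer $m=m(n)$ such that $|mM|$ defines a birational map for every big line bundle $M$ on a Calabi--Yau $n$-fold. As ${\rm Pic}(X)$ is countable, all these maps are embeddings near a very general point $x$. So some member of $|mM|$ passes through $x$ and does not contain $B$, and we may take $\beta=1/m$.

If the Picard number is one, then $M$ is ample, and $\eps(M)\ge1/n$ by \cite{EKL95}.
\end{proof}

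The next lemma is a standard consequence of the theory of the instability flag, due to Kempf \cite{Kempf78} and Ramanan--Ramanathan \cite{RR84}. Let $K=\C(X)$, with algebraic closure $\bar K$.

\begin{lemma}\label{l-kempf}
Let $\rho$ be a homogeneous polynomial representation of ${\rm GL}_n$, let $\cL$ be a line bundle and let $\cL\to\rho(\Omega)$ be a non-zero map. Give the elements of some basis of $\Omega_{\bar K}$ real weights, with sum $0$ and sum of squares $1$. Suppose that the image of $\cL_{\bar K}$ lies in the sum of the weight spaces of weight at least $\nu>0$.

Then there are subsheaves $E_i\subset\Omega$ with $0<\rk E_i<n$, and numbers $b_i>0$ with $\sum b_i\ge\nu/\sqrt n$, such that $\sum b_ic_1(E_i)-c_1(\cL)$ is pseudo-effective.
\end{lemma}
\begin{proof}
A generator $v$ of the image of $\cL_K$ is unstable for ${\rm SL}_n$. By \cite{Kempf78}, among the weighted filtrations normalized as above there is a unique one for which the lowest weight $\nu'$ of $v$ is maximal, and it is defined over $K$. We have $\nu'\ge\nu$. Extend this filtration to saturated subsheaves
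$$0=E_0\subsetneq E_1\subsetneq\dots\subsetneq E_t=\Omega,$$
with weights $w_1>\dots>w_t$. The numbers $\nu'w_i$ are rational.

By \cite[1.12]{RR84}, the component of $v$ of weight $\nu'$ is semistable for the Levi subgroup, after twisting by the character dual to $\nu'w$. In other words, some semi-invariant polynomial of degree $a>0$ with the corresponding character does not vanish on it. Let $J$ be the degree of $\rho$. Outside a subset of codimension two, the polynomial gives a non-zero map
$$\cL^{\otimes a}\to\bigotimes_{i=1}^t\det(E_i/E_{i-1})^{\otimes a(\nu'w_i+J/n)}.$$
Put $b_i=\nu'(w_i-w_{i+1})$ for $1\le i<t$. Since $c_1(\Omega)\equiv0$, the class $\sum b_ic_1(E_i)-c_1(\cL)$ is pseudo-effective. Finally, $w_1>0>w_t$, so
$$\sum b_i=\nu'(w_1-w_t)\ge\nu\max_i|w_i|\ge\nu/\sqrt n.\qedhere$$
\end{proof}

\begin{prop}\label{p-seshadri}
For every ample $\Q$-divisor $L$ we have
$$(L^n)^{1/n}\le(n+1)\Big(1+\frac{\sqrt n}{\beta}\Big)\eps(L).$$
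\end{prop}
\begin{proof}
We may assume that $L$ is Cartier. Put $\eps=\eps(L)$ and fix $\eps'>\eps$. For a large integer $k$, put $e=\lceil\eps'k\rceil$ and $h=h^0(X,kL)$.

Let $V_j\subset H^0(X,kL)\otimes\cO_X$ be the kernel of the map to $P^{j-1}(kL)$, where $V_0$ is the whole sheaf. Put
$$G_j=V_j/V_{j+1}\subset S^j\Omega\otimes\cO_X(kL).$$
At a general point $x$, the fiber of $G_j$ is the space of degree $j$ Taylor terms of the sections of $kL$ which vanish to order at least $j$ at $x$. Let $g_j=\rk G_j$ and $J=\sum jg_j$. Since $\sum g_j=h$ and $g_j\le s_j$, we have
\begin{equation}\label{e-J}
\frac Jh\ge\Big(\frac{n}{n+1}-o(1)\Big)k\,(L^n)^{1/n}\qquad\mbox{as }k\to\infty.\tag{$**$}
\end{equation}

The partial derivatives of a form in $G_j$ lie in $G_{j-1}$. Indeed, in local coordinates a section of $V_j$ is a function $\sum c_i(x)\tau_i(y)$, with $\tau_i\in H^0(X,kL)$, which vanishes to order $j$ along $y=x$. Let $\phi(x;u)$ be its term of degree $j$ in $u=y-x$. Applying $\partial/\partial x_i$ gives a section of $V_{j-1}$ whose term of degree $j-1$ is $-\partial\phi/\partial u_i$.

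Through a very general point $x$ there is an irreducible curve $B$ with $L\cdot B<\eps'\mult_xB$. Every section of $kL$ which vanishes to order $e$ at $x$ vanishes on $B$. So the forms in the fiber of $G_e$ at $x$ vanish on the tangent cone of $B$. It follows that the forms in $(G_e)_{\bar K}$ have a common zero $v\ne0$ in $(T_X)_{\bar K}$.

Let $\phi\in(G_j)_{\bar K}$ with $j\ge e$. Every partial derivative $\psi$ of $\phi$ of order $j-e$ satisfies $\partial_v^e\psi=e!\,\psi(v)=0$, and hence $\partial_v^e\phi=0$. Choose a basis $u_1,\dots,u_n$ of $\Omega_{\bar K}$ with $u_2(v)=\dots=u_n(v)=0$. We have shown that, for all $j$, every form in $(G_j)_{\bar K}$ has degree less than $e$ in $u_1$. Give $u_1$ the weight $1-n$ and the other $u_i$ the weight $1$. Then every monomial of such a form has weight at least $j-ne$. The sum of the squares of the weights is $n(n-1)<n^2$.

The $G_j$ are the graded pieces of a trivial bundle. So the line bundle $\cL=\bigotimes_j\det(G_j(-kL))$ has class $-hkL$. It comes with a non-zero map to $\bigotimes_j\wedge^{g_j}S^j\Omega$, whose image has weights at least $J-neh$.

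Suppose that $J>neh$. Then \eqref{l-kempf} applies with $\nu=(J-neh)/n$. By \eqref{e-big}, it gives big line bundles $M_i$ and numbers $b_i>0$ such that
$$hkL-\sum b_iM_i\ \mbox{ is pseudo-effective,}\qquad\sum b_i\ge\frac{J-neh}{n^{3/2}}.$$
Pseudo-effective classes are non-negative on every irreducible curve through a very general point. So \eqref{l-beta} gives $hk\eps\ge\beta\sum b_i$, and therefore
$$\frac Jh\le ne+\frac{n^{3/2}k\eps}{\beta}.$$
This inequality is trivially true if $J\le neh$. We combine it with \eqref{e-J}, divide by $k$, and let first $k\to\infty$ and then $\eps'\to\eps$.
\end{proof}

\begin{proof}[Proof of \eqref{t-main}]
By \eqref{l-eta} and \eqref{p-seshadri}, the number $\lambda$ in \eqref{t-nef} satisfies
$$\lambda\le\frac{(2n^2+1)A}{\eps(L)}\le\frac{B_n}{(L^n)^{1/n}},\qquad\mbox{where }B_n=(2n^2+1)A(n+1)\Big(1+\frac{\sqrt n}\beta\Big).$$
By \eqref{t-nef}(3), we may take $C_n=\binom{n+1}2B_n^2$. If the Picard number is one, then we may take $\beta=1/n$. In this case $B_n\le10^4(n+1)^8$, and so $C_n\le10^8(n+1)^{18}$.
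\end{proof}

\begin{proof}[Proof of \eqref{c-uniruled}]
By \eqref{t-nef}(3), the assumption implies that $\eta(L)<\infty$. So there is a uniruled prime divisor $D$ such that $(A/\eps(L))L-D$ is pseudo-effective. Intersecting with $L^{n-1}$ gives the bound on its degree.
\end{proof}

\begin{proof}[Proof of \eqref{c-curv}]
(1) As $h^{2,0}(X)=0$, every K\"ahler class is a limit of classes of ample $\Q$-divisors. So the inequality of \eqref{t-main} holds for all K\"ahler classes. For a Ricci-flat K\"ahler form $\omega$, the Chern--Weil formula shows that $\int_X|{\rm Rm}|^2\,d{\rm vol}$ is equal to $c_2(X)\cdot[\omega]^{n-2}$ times a positive constant which depends only on $n$. Since ${\rm Vol}(X)=[\omega]^n/n!$, the assertion follows.

(2) By Kodaira vanishing and Riemann--Roch, $h^0(X,L)=L^3/6+c_2(X)\cdot L/12$. The lower bound is Miyaoka's inequality, and the upper bound follows from \eqref{t-main}.
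\end{proof}

\begin{thebibliography}{EFGMS25}

\bibitem[AH21]{AH21} F. Anella and A. H\"oring, \emph{Twisted cotangent bundles of hyperk\"ahler manifolds}, J. \'Ec. polytech. Math. \textbf{8} (2021).

\bibitem[Bea83]{Beauville83} A. Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18} (1983), 755--782.

\bibitem[Bir23]{Birkar23} C. Birkar, \emph{Geometry of polarised varieties}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{137} (2023), 47--105.

\bibitem[BM16]{BM16} F. Bogomolov and M. McQuillan, \emph{Rational curves on foliated varieties}, in Foliation theory in algebraic geometry, Simons Symp., Springer, 2016, 21--51.

\bibitem[CP11]{CP11} F. Campana and T. Peternell, \emph{Geometric stability of the cotangent bundle and the universal cover of a projective manifold}, Bull. Soc. Math. France \textbf{139} (2011), 41--74.

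\bibitem[CP19]{CP19} F. Campana and M. P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{129} (2019), 1--49.

\bibitem[Dem92]{Demailly92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. \textbf{1} (1992), 361--409.

\bibitem[EKL95]{EKL95} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995), 193--219.

\bibitem[EFGMS25]{EFGMS25} P. Engel, S. Filipazzi, F. Greer, M. Mauri and R. Svaldi, \emph{Boundedness of some fibered K-trivial varieties}, preprint, 2025.

\bibitem[FG14]{FG14} O. Fujino and Y. Gongyo, \emph{Log pluricanonical representations and the abundance conjecture}, Compos. Math. \textbf{150} (2014), 593--620.

\bibitem[GO20]{GO20} F. Gounelas and J. C. Ottem, \emph{Remarks on the positivity of the cotangent bundle of a K3 surface}, \'Epijournal G\'eom. Alg\'ebrique \textbf{4} (2020).

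\bibitem[Gr\"u60]{Grunbaum60} B. Gr\"unbaum, \emph{Partitions of mass-distributions and of convex bodies by hyperplanes}, Pacific J. Math. \textbf{10} (1960), 1257--1261.

\bibitem[HX16]{HX16} C. D. Hacon and C. Xu, \emph{On finiteness of B-representations and semi-log canonical abundance}, Adv. Stud. Pure Math. \textbf{70} (2016), 361--377.

\bibitem[HK03]{HK03} J.-M. Hwang and J. Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. \textbf{325} (2003), 287--297.

\bibitem[KW14]{KW14} A. Kanazawa and P. M. H. Wilson, \emph{Trilinear forms and Chern classes of Calabi--Yau threefolds}, Osaka J. Math. \textbf{51} (2014).

\bibitem[Kem78]{Kempf78} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. (2) \textbf{108} (1978), 299--316.

\bibitem[Lan04]{Langer04} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. (2) \textbf{159} (2004), 251--276.

\bibitem[Laz04]{Lazarsfeld04} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

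\bibitem[MR82]{MR82} V. B. Mehta and A. Ramanathan, \emph{Semistable sheaves on projective varieties and their restriction to curves}, Math. Ann. \textbf{258} (1982), 213--224.

\bibitem[Miy87a]{Miyaoka87} Y. Miyaoka, \emph{The Chern classes and Kodaira dimension of a minimal variety}, Adv. Stud. Pure Math. \textbf{10} (1987), 449--476.

\bibitem[Miy87b]{Miyaoka87b} Y. Miyaoka, \emph{Deformations of a morphism along a foliation and applications}, Proc. Sympos. Pure Math. \textbf{46}, Part 1 (1987), 245--268.

\bibitem[Nak03]{Nakamaye03} M. Nakamaye, \emph{Seshadri constants and the geometry of surfaces}, J. Reine Angew. Math. \textbf{564} (2003), 205--214.

\bibitem[Nak04]{Nakayama04} N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs \textbf{14}, 2004.

\bibitem[Ogu14]{Oguiso14} K. Oguiso, \emph{Automorphism groups of Calabi--Yau manifolds of Picard number 2}, J. Algebraic Geom. \textbf{23} (2014), 775--795.

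\bibitem[Ope26]{OpenAI26} OpenAI, \emph{Log abundance in characteristic zero}, preprint, September 2026.

\bibitem[RR84]{RR84} S. Ramanan and A. Ramanathan, \emph{Some remarks on the instability flag}, Tohoku Math. J. (2) \textbf{36} (1984), 269--291.

\bibitem[Xu26]{Xu26} K. Xu, \emph{Picard ranks and Hodge numbers of Calabi--Yau varieties}, arXiv:2611.30618.

\bibitem[Yau78]{Yau78} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I}, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

\end{thebibliography}
\end{document}
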